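\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\DR}{DR}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
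\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Topological descent of positivity]{Topological descent of positivity of log canonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that positivity of the log canonical divisor descends along any surjective morphism from a projective log canonical pair to a smooth variety, once the base is given a boundary supported where the family fails to be a topological fiber bundle. In relative dimension \(d\), the coefficients of this boundary are \(1-2\alpha/(d+2)\), where \(\alpha\) is a log canonical threshold or a minimal exponent. They are optimal for every \(d\) and every half-integral \(\alpha\le (d+1)/2\).

As an application, we extend the superadditivity of the Kodaira dimension, with the numerical dimension on the base, from smooth families to topologically locally trivial families of log canonical pairs. We also show that a morphism from a smooth variety of non-negative Kodaira dimension onto \(\P^n\), whose general singular fibers are nodal, has a discriminant of degree at least \((d+2)(n+1)\).
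\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The theorems on descent of positivity of log canonical divisors are stated for morphisms which are smooth away from a boundary divisor. We show here that topological local triviality can take the place of smoothness, for arbitrary log canonical pairs, and that only an explicit fraction of the boundary is needed. We work over \(\C\). A log canonical pair \((X,\Delta)\) has \(X\) normal and irreducible and \(\Delta\) an effective \(\Q\)-divisor. A log smooth pair \((X,E)\) has \(X\) smooth and \(E\) reduced with simple normal crossings; its \textit{strata} are \(X\) and the irreducible components of the intersections of components of \(E\). We write \(\kappa\) for the Iitaka dimension and \(\kappa_\sigma\) for Nakayama's numerical dimension \cite{Nak04}.

Viehweg-Zuo \cite{VZ01} proved that a morphism from a smooth projective variety of non-negative Kodaira dimension onto \(\P^1\) has at least three singular fibers. Popa \cite{Pop21} conjectured more generally that the logarithmic Kodaira dimension is additive in smooth projective families, and Popa-Schnell \cite{PS22} proved several cases over projective bases. Using his logarithmic base change theorem, Park obtained the following.

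\begin{thm}[{\cite[Theorems 1.5, 1.7 and 1.12]{Par26}}]
\label{thm: Park}
Let \(f:(X,E)\to (Y,D)\) be a surjective morphism of projective log smooth pairs, with connected general fiber \(F\). Assume that \(E=f^{-1}(D)\) and that \(f\) is smooth over \(Y\setminus D\).
\begin{enumerate}
\item If \(K_X+(1-\epsilon)E\) is \(\Q\)-effective for some \(\epsilon>0\), then \(K_Y+(1-\delta)D\) is pseudo-effective for some \(\delta>0\).
\item If \(\kappa(X,K_X+E)=\kappa(F)+\dim Y\ge 0\), then \(K_Y+D\) is big.
\item If \(\kappa(Y,K_Y+D)\ge0\) and the very general fiber of the log Iitaka fibration of \((Y,D)\) has a good minimal model, then \(\kappa(X,K_X+E)\le\kappa(F)+\kappa(Y,K_Y+D)\).
\end{enumerate}
\end{thm}

Fujino-Fujisawa \cite{FF24} allowed horizontal components in \(E\), provided that all strata are smooth over \(Y\setminus D\). In that setting, the preprint \cite{Ope26c} removes the hypothesis in (3) and proves Popa's conjecture. These results need a smooth family, and they count each component of the discriminant with coefficient one, or with an unspecified coefficient less than one.

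We make no smoothness assumption. For the rest of the introduction, \((X,\Delta)\) is a projective log canonical pair, \(f:X\to Y\) is a surjective morphism to a smooth projective variety of positive dimension, and \(d=\dim X-\dim Y\). We call \(f\) \textit{topologically trivial at} \(y\in Y\) if \(y\) has an analytic neighborhood \(O\) over which the pair of spaces \((X,\Supp\Delta)\) is homeomorphic to \(O\times(X_y,X_y\cap\Supp\Delta)\), compatibly with the maps to \(O\).

We also use Saito's \textit{minimal exponent} \(\widetilde\alpha\) of a hypersurface in a smooth \(k\)-fold. It is the negative of the largest root of \(b(s)/(s+1)\), where \(b\) is the Bernstein-Sato polynomial. It is \(\infty\) for a smooth hypersurface and at most \(k/2\) otherwise, with equality for a node, and \(\min\{\widetilde\alpha,1\}\) is the log canonical threshold; see \cite{Sai94,MP20}.

\begin{defn}
\label{defn: boundary}
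For a prime divisor \(P\subset Y\), define \(\alpha_P\) by the first of the following rules that applies.
\begin{enumerate}
\item[(a)] If \(f\) is topologically trivial at the general points of \(P\), then \(\alpha_P=\infty\).
\item[(b)] Suppose that, over the generic point of \(P\), the pair \((X,\Supp\Delta)\) is log smooth, all of its strata \(S\) dominate \(Y\), and all the hypersurfaces \(f^*P|_S\subset S\) have minimal exponent greater than \(1\). Then \(\alpha_P\) is the least of these minimal exponents.
\item[(c)] Otherwise, \(\alpha_P\in[0,1]\) is the log canonical threshold of \(f^*P\) with respect to \((X,\Delta)\) over the generic point of \(P\).
\end{enumerate}
We set
\[
B_f:=\sum_{\alpha_P<\infty}\Big(1-\frac{2\alpha_P}{d+2}\Big)P.
\]
\end{defn}

The sum is finite by generic topological triviality, and its coefficients lie in \([0,1]\). For a finite cover of curves with \(\Delta=0\), the coefficient at \(P\) is \(1-1/e\), where \(e\) is the largest ramification index over \(P\). Our main result can thus be read as a Riemann-Hurwitz inequality.

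\begin{thm}[Topological Descent]
\label{thm: descent}
Let \(M\) be a pseudo-effective \(\Q\)-divisor on \(Y\). If \(K_X+\Delta-f^*M\) is \(\Q\)-effective, then
\[
K_Y+B_f-\frac{2}{d+2}M
\]
is pseudo-effective. In particular, if \(K_X+\Delta\) is \(\Q\)-effective (resp. big), then \(K_Y+B_f\) is pseudo-effective (resp. big).
\end{thm}

The same boundary controls the Kodaira dimension.

\begin{thm}
\label{thm: superadditivity}
Assume that \(f\) has connected fibers, and let \(F\) be a very general fiber. Then
\[
\kappa(X,K_X+\Delta)\le \kappa(F,K_F+\Delta|_F)+\kappa_\sigma(Y,K_Y+B_f).
\]
\end{thm}

In the setting of Theorem \ref{thm: Park} we have \(B_f=D\). Taking for \(M\) a small multiple of \(D\) gives (1), with an explicit \(\delta\). Theorem \ref{thm: superadditivity} gives (2), and also (3), whose hypothesis implies \(\kappa_\sigma=\kappa\) for \(K_Y+D\). Using only rule (a), we obtain the following extension to singular families.

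\begin{cor}
\label{cor: topological}
Let \(D\) be a reduced divisor on \(Y\). Assume that \(f\) has connected fibers and is topologically trivial at every point of \(Y\setminus D\). Then
\[
\kappa(X,K_X+\Delta)\le \kappa(F,K_F+\Delta|_F)+\kappa_\sigma(Y,K_Y+D).
\]
\end{cor}

No simultaneous resolution is assumed, and the trivializations need not preserve \(\Sing X\). By Thom's isotopy lemma, the corollary covers Whitney equisingular families of log canonical pairs. Examples \ref{ex: not lc} and \ref{ex: not proper} show that neither log canonicity nor properness can be dropped.

\begin{rmk}[\textbf{Abundance and additivity}]
\label{rmk: abundance}
The statements above do not depend on abundance. The proof gives Theorem \ref{thm: superadditivity} for a boundary with simple normal crossing support on a birational model of \(Y\). Hence \(\kappa_\sigma\) can be replaced by \(\kappa\) whenever good minimal models exist in dimension \(\dim Y\). This is classical for \(\dim Y\le 3\). In general it follows from the non-vanishing and log abundance theorems of the preprint \cite{Ope26a}, together with \cite{Has18}.

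Suppose moreover that \(D\) in Corollary \ref{cor: topological} has simple normal crossings and \(f^{-1}(D)\subset\lfloor\Delta\rfloor\). The subadditivity theorem of \cite{Ope26b}, applied on a log resolution, gives the opposite inequality. Granting these two preprints, we therefore have
\[
\kappa(X,K_X+\Delta)=\kappa(F,K_F+\Delta|_F)+\kappa(Y,K_Y+D).
\]
This is Popa's conjecture for topological fiber bundles of log canonical pairs.
\end{rmk}

The coefficients of \(B_f\) give new information even when \(X\) is smooth and \(\Delta=0\).

\begin{cor}
\label{cor: degree}
Let \(f:X\to\P^n\) be a surjective morphism from a smooth projective variety with \(\kappa(X)\ge0\). For each divisorial component \(P\) of the discriminant, let \(\widetilde\alpha_P\) be the minimal exponent of \(f^*P\) over the generic point of \(P\). Then
\[
\sum_P (d+2-2\widetilde\alpha_P)\deg P\ \ge\ (d+2)(n+1),
\]
and the inequality is strict if \(X\) is of general type. In particular, if the fiber over a general point of each \(P\) has only nodes, then \(\sum_P\deg P\ge (d+2)(n+1)\).
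\end{cor}

Since \(\widetilde\alpha_P>0\), this contains Park's bound \(\sum\deg P\ge n+2\) \cite[Corollary 1.10]{Par26}. For semistable families over \(\P^1\), it gives the bound \(2+4/d\) that Lu-Tan-Zuo \cite{LTZ18} proved for fibers with semiample canonical bundle.

Finally, the coefficients cannot be lowered at any half-integer.

\begin{thm}
\label{thm: optimal}
Let \(d\ge0\) and \(\alpha\in\{\frac12,1,\frac32,\dots,\frac{d+1}{2}\}\). There is a projective log smooth pair \((X,E)\) with a morphism \(f:X\to\P^1\) of relative dimension \(d\) such that \(K_X+E\) is effective, \(\alpha_0=\alpha\), \(\alpha_\infty=0\), and \(\deg(K_{\P^1}+B_f)=0\).
\end{thm}

\subsubsection*{\textnormal{\textbf{What is new.}}}

A log resolution of \((X,\Delta)\) may have singular fibers over points at which \(f\) is topologically trivial, so Theorem \ref{thm: Park} applied to a resolution gives too large a boundary. Our main technical result, Theorem \ref{thm: poles}, shows that the iterated Kodaira-Spencer classes of the resolution have no poles at such points, after a twist by the log discrepancy divisor. Elsewhere it bounds their poles in terms of \(\alpha_P\).

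Several ingredients come from earlier work. Exact Koszul complexes were used for such questions by Kov\'acs \cite{Kov96}, and through Hodge modules by Popa-Schnell \cite{PS14}. The closest precedent for rule (a) is \cite{Par22}, where Park uses intersection complexes to prove Viehweg hyperbolicity for Whitney equisingular families with Gorenstein rational singularities. The number \(d+2-2\alpha\) appears in the bound of Jung-Kim-Saito-Yoon \cite{JKSY22} for Brian\c{c}on-Skoda exponents, and we prove a version of their bound for complexes. The global step refines the Arakelov inequality of Viehweg-Zuo \cite{VZ06}. Versions over higher dimensional bases appear in \cite{KT24,She26,Ara26a,Ara26b}, and we claim no novelty for the constant \(d/2\) in Proposition \ref{prop: Arakelov}. We avoid fiber products, and with them the logarithmic base change theorem, because they change both \(d\) and \(\alpha_P\).

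\subsubsection*{\textnormal{\textbf{Overview of the paper.}}}

Section \ref{sec: poles} proves the bound on poles. Section \ref{sec: Higgs} turns it into a slope inequality, using logarithmic Higgs sheaves and the theorem of Campana-P\u aun. Section \ref{sec: proofs} proves Theorems \ref{thm: descent} and \ref{thm: superadditivity} and their corollaries. Section \ref{sec: examples} proves Theorem \ref{thm: optimal} and discusses the hypotheses.

\section{Poles of iterated Kodaira-Spencer classes}
\label{sec: poles}

\subsection{Log smooth models}

A \textit{model} consists of a projective log smooth pair \((X',E)\), a surjective morphism \(f':X'\to Y\) of relative dimension \(d\) to a smooth projective \(n\)-fold, a reduced divisor \(D\) on \(Y\), and an effective \(\Q\)-divisor \(A\) supported on \(E\). We require that \(f'^{-1}(D)\subset E\) and that all strata be smooth over \(Y\setminus D\).

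A morphism \(f:(X,\Delta)\to Y\) as in the introduction has a model, constructed as follows. Take a log resolution which is an isomorphism over the log smooth locus of \((X,\Supp\Delta)\). Choose \(D\) so that its strata are smooth over \(Y\setminus D\), and resolve the preimage of \(D\) by blowing up over \(D\). For the resulting morphism \(\pi:X'\to X\), put
\[
E=\pi^{-1}\big(\Sing X\cup\Supp\Delta\cup f^{-1}(D)\big),\qquad K_{X'}+E-A=\pi^*(K_X+\Delta).
\]
The log discrepancy divisor \(A\) is effective because \((X,\Delta)\) is log canonical.

Given a model, let \(\Theta\) be the kernel of \(T_{X'}(-\log E)\to f'^*T_Y\). Over \(Y\setminus D\), cup products of Kodaira-Spencer classes, followed by the inclusion \(\O_{X'}\subset\O_{X'}(\lfloor A\rfloor)\), define maps
\[
\tau:\Sym^iT_Y\to R^if'_*\big(\wedge^i\Theta(\lfloor A\rfloor)\big).
\]

Fix a component \(P\) of \(D\) and put \(G=f'^*P\). Let \(Y_P\) be a small affine neighborhood of the generic point of \(P\), with \'etale coordinates \(t,y_2,\dots,y_n\) in which \(D=(t=0)\). By generic smoothness, we may assume that the strata lying over \(P\) are smooth over \(P\). Over \(Y_P\), the sheaf \(\Theta\) is then locally free and dual to \(\Omega^1_{X'/Y}(\log E):=\Omega^1_{X'}(\log E)/f'^*\Omega^1_Y(\log D)\). For \(\beta\in\Q\), let \(\Lambda^i_\beta\) be the image of
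\[
H^i\big(f'^{-1}(Y_P),\wedge^i\Theta(\lfloor A+(\beta-1)G\rfloor)\big)\to H^i\big(f'^{-1}(Y_P\setminus P),\wedge^i\Theta(\lfloor A\rfloor)\big).
\]
We regard its elements as classes with a pole of order at most \(\beta\). These modules increase with \(\beta\), and \(t\Lambda^i_\beta=\Lambda^i_{\beta-1}\). The Kodaira-Spencer classes of logarithmic vector fields lie in \(H^1(f'^{-1}(Y_P),\Theta)\). Hence
\begin{equation}
\label{eqn: log fields}
\text{the classes of } t\partial_t,\partial_{y_2},\dots,\partial_{y_n} \text{ map } \Lambda^i_\beta \text{ into } \Lambda^{i+1}_\beta .
\end{equation}

\begin{defn}
For \(0\le j\le d\) and \(\alpha\in\Q\cup\{\infty\}\), put
\[
p_\alpha(j)=\begin{cases}
j+1-\alpha &\text{if } 0\le\alpha\le1,\\
\min\{\max\{j+1-\alpha,0\},\,d+2-2\alpha\} &\text{if } 1<\alpha\le\frac{d+1}2,\\
0&\text{if }\alpha=\infty.
\end{cases}
\]
We call \(\alpha\) \textit{admissible at} \(P\) if, for some \(Y_P\) and some coordinates as above,
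\[
\tau(\partial_t^j)\in\Lambda^j_{p_\alpha(j)}\qquad\text{for all } 0\le j\le d.
\]
\end{defn}

\begin{thm}
\label{thm: poles}
For the model of \(f:(X,\Delta)\to Y\) constructed above, the number \(\alpha_P\) of Definition \ref{defn: boundary} is admissible at each component \(P\) of \(D\).
\end{thm}

Case (c) is immediate. If \(0\le\alpha\le 1\) and \(A\ge\alpha G\) over \(Y_P\), then \(1\in\Lambda^0_{1-\alpha}\), so \(t^j\tau(\partial_t^j)\in\Lambda^j_{1-\alpha}\) by \eqref{eqn: log fields}. The same argument shows that \(\alpha=0\) is admissible for every model and every \(P\).

\subsection{Reduction to a curve}
\label{subsec: curve}

For \(b\gg0\), the class \(\tau(\partial_t^j)\) lies in \(\Lambda^j_b\). The quotient \(\Lambda^j_b/\Lambda^j_\beta\) is coherent and supported on \(P\), which is generically finite over \(\A^{n-1}\) via \((y_2,\dots,y_n)\). By generic flatness and base change, we can test whether \(\tau(\partial_t^j)\in\Lambda^j_\beta\) on the general fibers \(T\) of \(Y_P\to\A^{n-1}\).

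Restriction to \(T\) preserves log canonicity, the description of \(A\), and topological triviality. It does not decrease minimal exponents. Indeed, these are detected by Hodge ideals \cite[Corollary C]{MP20}, which commute with general restriction \cite[Theorem 13.1]{MP19}.

For the rest of this section we therefore replace \(Y\) by an affine curve \(T\), with an \'etale function \(t\) vanishing only at the point \(P\). We are free to shrink \(T\) around \(P\). Now \(\dim X=d+1\). We write \(\varphi\) for the pullback of \(t\) to any variety over \(T\).

The bundle \(\wedge^j\Theta\) is the kernel of the contraction with \(d\varphi/\varphi\) on \(\wedge^jT_{X'}(-\log E)\). Over \(T\setminus P\), the contraction \(\iota_{d\varphi}\) gives an exact sequence
\begin{equation}
\label{eqn: Yoneda}
0\to\wedge^j\Theta\to\wedge^jT_{X'}(-\log E)\to\cdots\to T_{X'}(-\log E)\to\O_{X'}\to0.
\end{equation}
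It is spliced from short exact sequences whose connecting maps are cup products with the Kodaira-Spencer class. Hence its extension class maps to \(\pm\tau(\partial_t^j)\).

We use Saito's mixed Hodge modules \cite{Sai88,Sai90}. For such a module \(\cM\) on a smooth variety with a function \(\varphi\), let \(\cB=\bigoplus_{k\ge0}\cM\partial_t^k\delta\) be its direct image under the graph embedding. We index the \(V\)-filtration so that, for left modules, \(\partial_tt-\beta\) is nilpotent on \(\gr_V^\beta\cB\). There are isomorphisms
\begin{equation}
\label{eqn: V}
\begin{aligned}
t&:F_pV^\beta\cB\xrightarrow{\sim}F_pV^{\beta+1}\cB &&(\beta>0),\\
\partial_t&:F_p\gr_V^\beta\cB\xrightarrow{\sim}F_{p+1}\gr_V^{\beta-1}\cB &&(\beta<1).
\end{aligned}
\end{equation}
The modules \(\gr_V^\beta\cB\) with \(0<\beta\le1\) make up the nearby cycles, and those with \(0\le\beta<1\) make up the vanishing cycles.

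\subsection{Topologically trivial families}

The key point in case (a) is the following vanishing. Koszul complexes are placed so that \(\wedge^i\) is in degree \(-i\).

\begin{lem}
\label{lem: Koszul}
Let \(V\) be a normal quasi-projective \(k\)-fold with a function \(\varphi\), and let \(\jmath:U\to V\) be a dense open subset. Assume that \(R\jmath_*\IC_U\) has no vanishing cycles along any fiber of \(\varphi\). Let \((V',E_V)\) be log smooth, and let \(\nu:V'\to V\) be a projective birational morphism which maps \(V'\setminus E_V\) isomorphically onto an open subset of \(U\). If \(\eta\in H^0(V',\omega_{V'}(E_V))\) has no poles on \(\nu^{-1}(U)\), then \(\eta\) maps to zero in
\[
\HH^0\Big(V',\big(\omega_{V'}(E_V)\otimes\wedge^\bullet T_{V'}(-\log E_V),\ \iota_{d\varphi}\big)\Big).
\]
\end{lem}

\begin{proof}
Embed \(V\) as a closed subvariety of a smooth variety \(W\) to which \(\varphi\) extends. For a filtered complex \(\cM\) of right \(\mathcal D_W\)-modules, put
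\[
\Kos(\cM)=\gr^F\cM\otimes^{L}_{\Sym T_W}\O_W,
\]
where \(T_W\) acts on \(\O_W\) through \(d\varphi\), and similarly on \(V'\). Laumon's formula \cite{Lau83} reads
\[
\gr^F\nu_+\cM'=R\nu_*\big(\gr^F\cM'\otimes^L_{\Sym T_{V'}}\nu^*\Sym T_W\big).
\]
It gives \(\Kos(\nu_+\cM')=R\nu_*\Kos(\cM')\). Take \(\cM'=\omega_{V'}(*E_V)\) with its Hodge filtration. By the logarithmic Spencer resolution, \(\Kos(\cM')\) is the complex in the statement.

The filtered complex \(\nu_+\cM'\) is strict. It computes the direct image of \(\Q^H[k]\) under the open immersion \(V'\setminus E_V\to V\). So it has no cohomology in negative degrees, and \(\cH^0\nu_+\cM'\) has no nonzero submodule supported outside this open set. In particular, there is a morphism \(\cH^0\nu_+\cM'\to\nu_+\cM'\) in the filtered derived category. By strictness, \(\eta\) is a section of \(F_{-k}\cH^0\nu_+\cM'=\nu_*\omega_{V'}(E_V)\).

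Put \(\cM=\cH^0\jmath_*\IC^H_U\). We claim that \(\eta\) comes from a section of \(F_{-k}\cM\). Let \(E_\eta\) be the polar divisor of \(\eta\), so that \(\eta\) comes from \(F_{-k}\cH^0\nu_+\omega_{V'}(*E_\eta)\). Since \(E_\eta\) is disjoint from \(\nu^{-1}(U)\), the map from this module to \(\cH^0\nu_+\cM'\) factors through \(\cH^0\jmath_*\nu_*\Q^H_{\nu^{-1}(U)}[k]\). By the decomposition theorem, the latter is the direct sum of \(\cM\) and a module supported outside \(V'\setminus E_V\). The second summand maps to zero, which proves the claim.

It remains to show that \(\Kos(\cM)=0\). For this it suffices that the characteristic variety of \(\cM\) miss the graph of \(d\varphi\). We check this along the fiber \(\varphi=0\); the other fibers are the same. The absence of vanishing cycles and \eqref{eqn: V} give \(\cB=V^1\cB\) and
\[
\gr^F\cB/t\gr^F\cB=\gr^F(V^1\cB/V^2\cB).
\]
The right side is finitely generated over \(\Sym T_W\), because the Hodge filtration on nearby cycles is good. Thus the part of the characteristic variety of \(\cB\) over \(t=0\) is finite over \(T^*W\). Being conic, it does not contain the covector \(dt\) at any point. This is the required assertion about \(\cM\).
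\end{proof}

The next lemma allows us to choose \(U\) in purely topological terms. Its second part is known; see \cite{PP24}.

\begin{lem}
\label{lem: manifold}
Let \(U\) be a normal \(k\)-fold which is a topological manifold.
\begin{enumerate}
\item A normal cyclic cover of \(U\) which is \'etale over the smooth locus is \'etale.
\item If \(U\) is log canonical, then it has rational singularities.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let \(O\subset U\) be an open subset homeomorphic to \(\mathbb R^{2k}\), and put \(S=O\cap\Sing U\). Since \(S\) has real dimension at most \(2k-4\), Alexander duality gives \(H_1(O\setminus S,\Z)\cong H_c^{2k-2}(S,\Z)=0\). So the cover is trivial over \(O\setminus S\), and by normality over \(O\).

For (2), let \(\nu:U'\to U\) be a resolution. We have \(\Q^H_U[k]=\IC^H_U\), so \(\Q^H_U\to\nu_*\Q^H_{U'}\) has a left inverse. Moreover, \(U\) is Du Bois by \cite{KK10}. Applying \(\gr^F_0\DR\) and using \cite{Sai00}, we find that \(\O_U\to R\nu_*\O_{U'}\) has a left inverse. By \cite{Kov00}, this implies that \(U\) has rational singularities.
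\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: poles} in case (a)]
Consider the complex
\[
\cK=\big(\wedge^\bullet T_{X'}(-\log E)\otimes\O_{X'}(\lfloor A\rfloor),\ \iota_{d\varphi}\big).
\]
We first prove that, after shrinking \(T\),
\begin{equation}
\label{eqn: one is zero}
1=0\quad\text{in }\HH^0(X',\cK).
\end{equation}

Let \(Z\subset X\) be the union of \(\Supp\Delta\) and the set of points at which \(X\) is not a topological manifold. It is closed and is a union of strata of an algebraic Whitney stratification, so it is Zariski closed. Any trivialization of \((X,\Supp\Delta)\) over a disc around \(P\) also trivializes \((X,Z)\).

Choose \(N\) such that \(N(K_X+\Delta)\) is Cartier, and let \(X^\times\to X\) be the associated \(\C^*\)-bundle. The invariant form on its fibers identifies \(K_{X^\times}\) with the pullback of \(K_X\). So \(X^\times\) carries a tautological rational \(N\)-canonical form, whose divisor is the pullback of \(-N\Delta\). Let \(V\to X^\times\) be the normal connected cyclic cover obtained by adjoining an \(N\)-th root \(\eta\) of this form, and let \(\jmath:U\to V\) be the preimage of \(X\setminus Z\). By Lemma \ref{lem: manifold}, \(U\) is \'etale over \(X^\times\) and has rational singularities. In particular, \(U\) is a topological manifold, and \(\eta\) has no poles on a resolution of \(U\).

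Up to a shift, the direct image of \(R\jmath_*\IC_U\) on \(X^\times\) is the direct image of a local system on the complement of the preimage of \(Z\). By the trivialization, near the fiber over \(P\) this complex is locally pulled back from that fiber, so it has no vanishing cycles there. As \(V\to X^\times\) is finite, the same holds for \(R\jmath_*\IC_U\). Only finitely many other fibers carry vanishing cycles, and we remove them.

The normalization \(V''\) of \(X'\times_XX^\times\) in \(\C(V)\) is a cyclic cover branched along a simple normal crossing divisor. Let \(V'\to V''\) be a projective toroidal resolution, let \(\rho:V'\to X'\) be the projection, and put \(E_V=\rho^{-1}(E)\). Since \(V'\) is log \'etale over \(X'\times_XX^\times\), the divisor of \(\eta\) as a section of \(\omega_{V'}(E_V)\) is \(\rho^*A\ge0\). By Lemma \ref{lem: Koszul}, the section \(1\) is zero in the hypercohomology of \(\wedge^\bullet T_{V'}(-\log E_V)\otimes\O_{V'}(\rho^*A)\).

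The differential of \(\rho\) maps this complex to \(\rho^*\wedge^\bullet T_{X'}(-\log E)\otimes\O_{V'}(\rho^*A)\), and sends \(1\) to \(1\). The divisor \(\rho^*A\) is pulled back from a Cartier divisor on \(V''\), which has rational singularities and is affine over \(X'\). Hence \(R\rho_*\O_{V'}(\rho^*A)\) is a sheaf. Take the normalized trace to \(X'\times_XX^\times\), and then project to the \(\C^*\)-invariant part. This is an \(\O_{X'}\)-linear map
\[
\rho_*\O_{V'}(\rho^*A)\to\O_{X'}(\lfloor A\rfloor)
\]
which sends \(1\) to \(1\). The projection formula now gives \eqref{eqn: one is zero}.

Let \(\cK^{\ge-j}\) and \(\cK^{<-j}\) be the stupid truncations. By \eqref{eqn: one is zero}, the class \(1\in\HH^0(\cK^{\ge-j})\) is the image of a class \(c\in\HH^{-1}(\cK^{<-j})\) under the connecting map, which is given by \(\iota_{d\varphi}\). Contraction with \(d\varphi/\varphi\) is a map of complexes
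\[
\cK^{<-j}\to\wedge^j\Theta(\lfloor A\rfloor)[j+1].
\]
It sends \(c\) to a class \(c'\in H^j(X',\wedge^j\Theta(\lfloor A\rfloor))\). By \eqref{eqn: Yoneda}, we have \(tc'=\pm\tau(\partial_t^j)\) over \(T\setminus P\). Therefore \(\tau(\partial_t^j)\in t\Lambda^j_1=\Lambda^j_0\).
\end{proof}

\subsection{Fibers with large minimal exponent}

We turn to case (b), and write \(\alpha=\alpha_P\). Here \((X,H)\) is log smooth, with \(H=\Supp\Delta\), and \(\pi\) is an isomorphism over \(T\setminus P\). Let \(\cB\) be the graph module of \(\O_X(*H)\), with the Hodge filtration indexed so that its lowest piece is \(F_0\cB=\O_X(H)\delta\). Consider the complexes of coherent \(\O_X\)-modules
\[
K_j^\beta=\big[\gr^F_{j-d-1}V^\beta\cB\to\Omega^1_X\otimes\gr^F_{j-d}V^\beta\cB\to\cdots\to\omega_X\otimes\gr^F_jV^\beta\cB\big],
\]
in degrees \(-d-1,\dots,0\). For \(\beta\ll0\), this is the complex \(K_j\) formed from \(\cB\) itself. Multiplication by \(\varphi\) maps \(K_j^\beta\) to \(K_j^{\beta+1}\). Put \(C_j^\beta=K_j^\beta/K_j^{>\beta}\).

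By the filtered logarithmic comparison theorem, \(K_j\) is quasi-isomorphic to its subcomplex
\[
\Omega_X^{d+1-j}(\log H)\,\delta\to\cdots\to\omega_X(H)\,\partial_t^j\delta,
\]
whose differential is \(\pm d\varphi\wedge\). Over \(T\setminus P\), this identifies \(K_j\) with \(\Omega^{d-j}_{X/T}(\log H)[j]\). The last term defines a class
\[
e_j\in\HH^0\big(X,K_j\otimes\omega_X(H)^{-1}\big),
\]
whose restriction over \(T\setminus P\) is, up to sign, the extension class of \eqref{eqn: Yoneda}.

\begin{lem}
\label{lem: comparison}
For \(\beta>0\), this identification over \(T\setminus P\) extends to an isomorphism
\[
K_j^\beta\simeq R\pi_*\Big(\Omega^{d-j}_{X'/T}(\log E)\big(\lfloor(1-\beta)G\rfloor\big)\Big)[j].
\]
\end{lem}

\begin{proof}
Let \(H'\) be the strict transform of \(H\), and form \(\cB'\) and \(K_j'^\beta\) from \(\O_{X'}(*H')\). The direct image of \(\cB'\) under \(\pi\) is bistrict for \(F\) and \(V\), and \(V\) induces the \(V\)-filtration on its cohomology modules \cite[3.3.17]{Sai88}, \cite[2.14]{Sai90}. For \(\beta>0\), the filtered module \(V^\beta\) of a mixed Hodge module is determined by the restriction to \(t\neq0\) \cite[3.1.7, 3.2.2]{Sai88}. Hence \(\pi_+(V^\beta\cB',F)\simeq(V^\beta\cB,F)\). Passing to graded de Rham complexes gives \(R\pi_*K_j'^\beta\simeq K_j^\beta\), and this is the identity over \(T\setminus P\).

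It remains to see that \(K_j'^\beta\) has cohomology only in degree \(-j\), equal to the indicated sheaf of relative forms. This is a local statement on \(X'\). For \(H'=0\), it follows by taking graded de Rham complexes in the result of Chen-Musta\c{t}\u{a} \cite[Section 4]{CM25}. They show that the right module associated with \(V^\beta\cB'\) has the filtered resolution
\[
\O_{X'}(-\lceil\beta G\rceil)\otimes\Omega^\bullet_{X'/T}(\log E)\otimes\mathcal D_{X'},
\]
with augmentation \(\eta\mapsto(d\varphi/\varphi\wedge\eta)\delta\). In general, \(X'\) is locally a product \(X_1\times X_2\), where \(\varphi\) is a monomial on \(X_1\) and \(H'\) is the preimage of a divisor \(H_2\subset X_2\). Then \(V^\beta\cB'\) is the filtered external product of the corresponding module on \(X_1\) with \(\O_{X_2}(*H_2)\), and the K\"unneth formula applies.
\end{proof}

\begin{lem}
\label{lem: range}
For \(\beta<1\), the complex \(C_j^\beta\) is acyclic unless \(\alpha\le\beta+j\le d+1-\alpha\).
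\end{lem}

\begin{proof}
By \eqref{eqn: V}, we may assume \(0\le\beta<1\), allowing any \(j\in\Z\). The weight graded pieces of \(\O_X(*H)\) are sums of the constant Hodge modules of the strata \(S\), with Tate twist \(-\operatorname{codim}S\). The functor \(\gr^F\gr_V\) is exact on mixed Hodge modules. So \(C_j^\beta\) is an iterated extension of the complexes with the same indices for the functions \(\varphi|_S\). Since \(\dim S\le d+1\), we may assume \(H=0\).

Saito's criterion says that, for \(j\ge0\) and \(0<\beta'\le1\), we have \(\widetilde\alpha\ge j+\beta'\) if and only if \(F_j\cB\subset V^{\beta'}\cB\); see \cite[Section 2]{CM25}. If \(\beta+j<\alpha\), it gives \(F_j\cB\subset V^{>\beta}\cB\), and so \(C_j^\beta=0\).

Vanishing cycles are self-dual, with Tate twist \(d\) on the non-unipotent part and \(d+1\) on the unipotent part \cite[2.6]{Sai90}. Since \(\gr^F\DR\) commutes with duality, Grothendieck duality exchanges \(C_j^\beta\) with \(C_{d-j}^{1-\beta}\) for \(0<\beta<1\), and \(C_j^0\) with \(C^0_{d+1-j}\). In both cases \(\beta+j\) is replaced by \(d+1-(\beta+j)\). This gives the upper bound.
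\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: poles} in case (b)]
We have \(A\ge K_{X'}+E-\pi^*(K_X+H)\) and \(\Omega^d_{X'/T}(\log E)\cong\omega_{X'}(E-G)\). So for \(\beta>0\), Lemma \ref{lem: comparison} shows that restriction over \(T\setminus P\) maps \(\HH^0(X,K_j^\beta\otimes\omega_X(H)^{-1})\) into \(\Lambda^j_{1-\beta}\).

Put \(\beta_0=\min\{1,\alpha-j\}\). By Lemma \ref{lem: range}, the inclusion \(K_j^{\beta_0}\subset K_j\) is a quasi-isomorphism. Hence \(t^ae_j\) lifts to \(K_j^{\beta_0+a}\) for every integer \(a\ge0\). Taking \(a\) large and dividing by \(t^a\), we get \(\tau(\partial_t^j)\in\Lambda^j_{1-\beta_0}\), where \(1-\beta_0=\max\{j+1-\alpha,0\}\).

Now take \(a=\lfloor d+2-2\alpha\rfloor\ge1\). It remains to prove that \(\tau(\partial_t^j)\in\Lambda^j_a\). This is already known if \(\beta_0+a\ge1\). Otherwise \(\beta_0=\alpha-j\), and every \(\beta\in[\beta_0+a,1)\) satisfies
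\[
\beta+j\ge\alpha+a>d+1-\alpha.
\]
By Lemma \ref{lem: range}, the inclusion \(K_j^1\subset K_j^{\beta_0+a}\) is a quasi-isomorphism. So \(t^ae_j\) lifts to \(K_j^1\), and \(t^a\tau(\partial_t^j)\in\Lambda^j_0\).
\end{proof}

\section{Logarithmic Higgs sheaves and a slope inequality}
\label{sec: Higgs}

In this section we fix a model \((X',E,f',D,A)\) in which \(D\) has simple normal crossings, and an admissible number \(\alpha_P\) for each component \(P\) of \(D\). For other prime divisors, we put \(\alpha_P=\infty\). Set
\[
w(\alpha)=\begin{cases}1&\text{if }\alpha\le1,\\ (d+2-2\alpha)/d&\text{if }1<\alpha<\infty,\\ 0&\text{if }\alpha=\infty,\end{cases}
\]
and
\[
D_w=\sum_P w(\alpha_P)P,\qquad \Gamma=\sum_P\max\{1-\alpha_P,0\}P.
\]

\begin{prop}
\label{prop: Arakelov}
Let \(\Delta_Y\ge D_w\) be a \(\Q\)-divisor with simple normal crossing support and coefficients at most \(1\), such that \(K_Y+\Delta_Y\) is pseudo-effective. Let \(N>0\) be an integer with \(NA\) integral, and let
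\[
0\neq\cE\subset f'_*\O_{X'}\big(N(K_{X'/Y}+E-A)\big)
\]
be a coherent subsheaf. Then
\[
\frac d2(K_Y+\Delta_Y)+\Gamma-\frac{c_1(\cE)}{N\rk\cE}
\]
is pseudo-effective.
\end{prop}

\subsection{Positivity theorems and staircases}

A curve class \(C\) is \textit{movable} if it is non-negative on effective divisors. A divisor is pseudo-effective exactly when it is non-negative on all movable classes. Harder-Narasimhan filtrations exist for the slope \(\mu_C\), and reflexive tensor products of \(\mu_C\)-semistable sheaves are \(\mu_C\)-semistable \cite{GKP16}. We need two further results.

Let \(\varpi:Y^\sharp\to Y\) be a smooth Galois Kawamata cover adapted to \(\Delta_Y\). The orbifold tangent bundle \(T^\sharp\subset\varpi^*T_Y\) has first Chern class \(-\varpi^*(K_Y+\Delta_Y)\). Over the generic point of a divisor \(P=(t=0)\) with coefficient \(\delta_P\) in \(\Delta_Y\), it is generated by \(t^{\delta_P}\partial_t,\partial_{y_2},\dots,\partial_{y_n}\).

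\begin{thm}[{\cite[Theorem 1.3]{CP19}}]
\label{thm: CP}
If \(K_Y+\Delta_Y\) is pseudo-effective and \(C\) is a movable class on \(Y\), then every nonzero subsheaf of \(T^\sharp\) has non-positive slope with respect to \(\varpi^*C\).
\end{thm}

\begin{thm}[{\cite[Theorem 3.3 and Section 6]{FF24}}]
\label{thm: FF}
Let \((Q,S)\) be a projective log smooth pair. Let \((\cH,\theta)\) be the logarithmic Higgs bundle of an admissible graded polarizable variation of mixed Hodge structure on \(Q\setminus S\), formed from the extension with residues in \([0,1)\). Then the dual of a line bundle contained in \(\ker\theta\) is pseudo-effective.

Let \(h:(Z,E_Z)\to(Q,S)\) be a morphism of projective log smooth pairs of relative dimension \(d\), with \(h^{-1}(S)\subset E_Z\) and all strata smooth over \(Q\setminus S\). For the degree \(d\) cohomology of the fibers of \(Z\setminus E_Z\), we have \(\cH=\bigoplus_iR^ih_*\Omega^{d-i}_{Z/Q}(\log E_Z)\) outside a subset of codimension two.
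\end{thm}

It follows that \(-c_1(\cF)\) is pseudo-effective for every \(\theta\)-stable subsheaf \(\cF\subset\cH\). Indeed, let \(r=\rk\cF\). The \(r\)-th exterior power of the extension has non-negative residues, so \(\wedge^r\cH\) embeds in the Higgs bundle of the \(r\)-th exterior power of the variation. The Higgs field kills \(\det\cF\), because it is nilpotent on \(\cF\).

A \textit{staircase} is a finite subset of \(\Z_{\ge0}^n\) which is closed under decreasing a coordinate. Every finite dimensional quotient algebra of a polynomial ring has a basis of monomials whose exponents form a staircase, namely the monomials outside an initial ideal.

\begin{lem}
\label{lem: staircase}
Let \(\Sigma\) be a staircase with \(r\) elements, all of total degree at most \(d\). Then, for each \(i\),
\[
\sum_{m\in\Sigma}m_i\le\frac{rd}2,\qquad\text{and}\qquad
\sum_{m\in\Sigma}p_\alpha(m_1)\le w(\alpha)\sum_{m\in\Sigma}m_1+r\max\{1-\alpha,0\}.
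\]
\end{lem}

\begin{proof}
Fixing all coordinates but one, we reduce to an interval \(\{0,\dots,l\}\) with \(l\le d\). The first inequality is then clear, and so is the second if \(\alpha\le1\) or \(\alpha=\infty\). In the remaining case, put \(g(j)=p_\alpha(j)-w(\alpha)j\) for real \(j\in[0,d]\). We have \(g(d-j)=-g(j)\). On \([0,d/2]\), the function \(g\) is convex and vanishes at both ends, so it is non-positive. This settles the case \(l\le d/2\). For \(l>d/2\), the symmetry gives \(\sum_{j\le l}g(j)=\sum_{j<d-l}g(j)\le0\).
\end{proof}

\subsection{Construction of the Higgs sheaf}

We start the proof of Proposition \ref{prop: Arakelov}. Fix a movable class \(C\). Replacing \(\cE\) by its maximal destabilizing subsheaf, we may assume that \(\cE\) is \(\mu_C\)-semistable. We must show that
\begin{equation}
\label{eqn: goal}
\mu_C(\cE)\le N\Big(\frac d2(K_Y+\Delta_Y)+\Gamma\Big)\cdot C.
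\end{equation}

Let \(y\in Y\) and \(s\in\cE\otimes\C(y)\) be general. View \(s\) as a section of \(\omega_{X'_y}(E_y)^{\otimes N}\) vanishing along \(NA_y\). Let \(Z_s\) be a log resolution of the cover \(\sigma^N=s\), with boundary the preimage of \(E_y\). Contracting \(\tau\) with \(\sigma\) and pulling back forms gives maps
\[
\Sym^iT_yY\to H^i\big(Z_s,\Omega^{d-i}_{Z_s}(\log)\big).
\]
Let \(I(y,s)\subset\Sym T_yY\) be the direct sum of their kernels. It is zero in degree \(0\) and contains all degrees greater than \(d\). It is unchanged when \(s\) is rescaled. It is also independent of the resolution, since pullback by a proper birational morphism of smooth varieties is injective on cohomology and strict for the Hodge filtration.

Choose \(l\ge2\) so that the codimension \(r\) of \(\bigcap_{k=1}^lI(y,s_k)\), for general \((y,s_1,\dots,s_l)\), is as large as possible. For general \((y,s_1,\dots,s_{2l})\), the intersections over the first \(l\) and over the last \(l\) sections both equal the intersection over all \(2l\). So the intersection depends only on \(y\). It defines a graded subspace \(I\subset\Sym T_Y\otimes\C(Y)\) of codimension \(r\ge1\). Let \(R\) be the quotient.

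Let \(Y_0\subset Y\) be the locus where \(\cE\) is locally free; its complement has codimension at least two. Let \(b:\mathbf P\to Y_0\) be the bundle of lines in \(\cE^{\oplus l}\). Choose a smooth projective compactification \(\overline{\mathbf P}\) mapping to \(Y\), and extend the tautological bundle \(\O(-1)\) to it. By the Bloch-Gieseker covering construction and resolution of singularities, we find the following data.
\begin{enumerate}
\item A generically finite morphism \(q:Q\to\overline{\mathbf P}\) from a smooth projective variety, and a line bundle \(L\) with \(L^{\otimes N}=q^*\O(-1)\). We write \(\gamma:Q\to Y\) for the induced map. We also adjoin to \(\C(Q)\) a sufficiently divisible root of a function having order one along each component of \(D\). Then \(\ord_{P'}(\gamma^*P)\,p_{\alpha_P}(j)\in\Z\) whenever a prime divisor \(P'\subset Q\) dominates \(P\subset D\).
\item A morphism \(h:(Z,E_Z)\to(Q,S)\) as in Theorem \ref{thm: FF}, with \(\gamma^{-1}(D)\subset S\), and a morphism \(\psi:Z\to X'\) over \(\gamma\), with \(E_Z=\psi^{-1}(E)\cup h^{-1}(S)\). Here \(Z\) may be disconnected, and the general fiber of \(h\) is \(Z_{s_1}\sqcup\dots\sqcup Z_{s_l}\).
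\end{enumerate}
Over \(q^{-1}(\mathbf P)\), the roots of the tautological sections form a section \(\sigma\) of the line bundle \(\psi^*\omega_{X'/Y}(E)\otimes h^*L^{-1}\), with \(\operatorname{div}\sigma\ge\psi^*A\).

Let \(\cH\) be the Higgs bundle of \(h\). The maps above give a map
\[
\Phi:L\otimes\gamma^*\Sym T_Y\dashrightarrow\cH,
\]
defined at the generic point of \(Q\), with kernel \(L\otimes\gamma^*I\). Pullback of forms and multiplication by \(\sigma\) are compatible with the Koszul filtrations, hence with the connecting homomorphisms, as in \cite{VZ01} and \cite[Section 3.1]{Par26}. Thus
\[
\theta_v\Phi(u)=\pm\Phi\big(d\gamma(v)\cdot u\big)
\]
for every vector field \(v\) on \(Q\) and every homogeneous \(u\). Since \(d\gamma\) is generically surjective, \(I\) is an ideal and \(R\) is a graded algebra. The same formula shows that the saturated subsheaf \(\cF\subset\cH\) spanned by the image of \(\Phi\) is \(\theta\)-stable. It has rank \(r\), and \(-c_1(\cF)\) is pseudo-effective.

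\subsection{Degree estimates: Proof of Proposition \ref{prop: Arakelov}}

Let \(\cG\) be the image of \(\Sym T^\sharp\) in \(R\otimes\C(Y^\sharp)\). It is a torsion free sheaf of algebras of rank \(r\). Fix a generator \(\varepsilon\) of the line \(\det R\). Its divisor, as a rational section of \(\det\cG\), is Galois invariant. It therefore equals \(\varpi^*\Xi\) for a \(\Q\)-divisor \(\Xi\) on \(Y\).

\textit{Step 1.} We claim that
\begin{equation}
\label{eqn: step one}
\Xi\cdot C\ge-\frac{rd}2(K_Y+\Delta_Y)\cdot C.
\end{equation}
Let \(T_1,T_2,\dots\) be the Harder-Narasimhan quotients of \(T^\sharp\) for \(\varpi^*C\). Their slopes \(\mu_a\) are non-positive by Theorem \ref{thm: CP}. We discard a subset of codimension two so that they are locally free. Give the \(a\)-th step of the filtration the weight \((d+1)^a\), and filter \(\Sym T^\sharp\) and \(\cG\) by total weight. In degrees at most \(d\), the weight determines the multidegree. So \(\gr\cG\) is a multigraded quotient algebra of \(\bigotimes_a\Sym T_a\).

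The piece of multidegree \((k_a)\) is a quotient of a semistable sheaf of slope \(\sum k_a\mu_a\). Its degree is therefore at least its rank times this number. Choose generic bases of the \(T_a\), and let \(\lambda_i\le0\) be the slope attached to the \(i\)-th of these \(n\) vectors. Take a staircase basis \(\Sigma\) of the generic fiber of \(\gr\cG\). Lemma \ref{lem: staircase} gives
\[
c_1(\cG)\cdot\varpi^*C\ \ge\ \sum_{i=1}^n\lambda_i\sum_{m\in\Sigma}m_i\ \ge\ \frac{rd}2\sum_{i=1}^n\lambda_i=\frac{rd}2\,c_1(T^\sharp)\cdot\varpi^*C,
\]
which is \eqref{eqn: step one}.

\textit{Step 2.} Through \(\Phi\), the element \(\varepsilon\) is also a rational section of \(\det\cF\otimes L^{-r}\). Let \(P'\subset Q\) be a prime divisor which dominates a divisor of \(\mathbf P\). We claim that
\begin{equation}
\label{eqn: step two}
\ord_{P'}\varepsilon\ge\ord_{P'}\gamma^*(\Xi-r\Gamma).
\end{equation}
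If \(P'\) dominates \(Y\), then \(\Phi\) is regular along \(P'\), and the claim is clear. Otherwise \(P'\) dominates a prime divisor \(P\subset Y\), since \(b\) is flat. Put \(e=\ord_{P'}\gamma^*P\). Take coordinates along \(P\), chosen as in the definition of admissibility if \(P\subset D\), and write \(\partial^m=\partial_t^{m_1}\partial_{y_2}^{m_2}\cdots\partial_{y_n}^{m_n}\).

We show first that \(\Phi(\partial^m)\) has a pole of order at most \(e\,p_{\alpha_P}(m_1)\) along \(P'\). If \(P\not\subset D\), then \(\tau\) and \(\Phi\) are regular. If \(P\subset D\), then admissibility and \eqref{eqn: log fields} give \(\tau(\partial^m)\in\Lambda^i_\beta\), with \(i=|m|\) and \(\beta=p_{\alpha_P}(m_1)\). Over \(Y_P\) we have \(\omega_{X'/Y}(E)=\Omega^d_{X'/Y}(\log E)(G)\). Since \(\operatorname{div}\sigma\ge\psi^*A\), contraction with \(\sigma\) and pullback of forms give a map
\[
\psi^*\big(\wedge^i\Theta(\lfloor A+(\beta-1)G\rfloor)\big)\otimes h^*L\to\Omega^{d-i}_{Z/Q}(\log E_Z)\otimes h^*\O_Q(e\beta P')
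\]
over the generic point of \(P'\). This proves the bound on the pole.

Now consider the stalk of \(\cG\) at a prime divisor over \(P\). It is free over a discrete valuation ring, and is generated as an algebra by \(t^{\delta_P}\partial_t,\partial_{y_2},\dots,\partial_{y_n}\). Take a staircase basis \(\Sigma\) of its reduction modulo the maximal ideal. By Nakayama's lemma, the elements \(t^{\delta_Pm_1}\partial^m\) with \(m\in\Sigma\) form a basis of the stalk. Write \(\bigwedge_{m\in\Sigma}\partial^m=u\,\varepsilon\), with \(u\in\C(Y)^*\). Then
\[
\ord_P\Xi=-\ord_Pu-\delta_P\sum_{m\in\Sigma}m_1,\qquad
\ord_{P'}\varepsilon\ge-e\ord_Pu-e\sum_{m\in\Sigma}p_{\alpha_P}(m_1).
\]
Since \(\delta_P\ge w(\alpha_P)\), Lemma \ref{lem: staircase} gives \eqref{eqn: step two}.

\textit{Step 3.} Push forward the pseudo-effective class \(-c_1(\cF)\) by \(q\), and use \eqref{eqn: step two}. Writing \(\xi=c_1(\O(1))\), we find that
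\[
\xi+Nb^*(\Gamma-\Xi/r)
\]
is the restriction to \(\mathbf P\) of a pseudo-effective \(\Q\)-divisor on \(\overline{\mathbf P}\). An ample divisor on \(\overline{\mathbf P}\) restricts to \(a\xi+b^*H\), for some \(a>0\) and some divisor \(H\) on \(Y\). Hence, for rational \(\epsilon>0\) and sufficiently divisible \(k\), the sheaf
\[
\Sym^{k(1+\epsilon a)}\big((\cE^*)^{\oplus l}\big)\otimes\O_Y\big(kN(\Gamma-\Xi/r)+k\epsilon H\big)
\]
has a nonzero section on \(Y_0\). Its reflexive hull is \(\mu_C\)-semistable, so its slope is non-negative. Letting \(\epsilon\to0\), we obtain \(\mu_C(\cE)\le N(\Gamma-\Xi/r)\cdot C\). Together with \eqref{eqn: step one}, this proves \eqref{eqn: goal}. \qed

\section{Proofs}
\label{sec: proofs}

We first remove the assumption that \(K_Y+\Delta_Y\) is pseudo-effective.

\begin{prop}
\label{prop: main}
In the setting of Section \ref{sec: Higgs}, put \(B=\sum_{\alpha_P<\infty}\big(1-\frac{2\alpha_P}{d+2}\big)P\). Let \(NA\) be integral, and let \(\cE\) be a nonzero subsheaf of \(f'_*\O_{X'}(N(K_{X'}+E-A))\) such that \(M=c_1(\cE)/(N\rk\cE)\) is pseudo-effective. Then \(K_Y+B-\frac2{d+2}M\) is pseudo-effective.
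\end{prop}

\begin{proof}
The definitions give \(\frac d2D_w+\Gamma=\frac{d+2}2B\) and \(B\le D_w\). Fix an ample divisor \(H\), and let \(c>0\) be a rational number such that \(K_Y+D_w+cH\) is pseudo-effective. Represent \(cH\) by a small multiple of a general very ample divisor. Proposition \ref{prop: Arakelov}, applied to \(\Delta_Y=D_w+cH\) and \(\cE\otimes\omega_Y^{-N}\), shows that
\begin{equation}
\label{eqn: iteration}
K_Y+B+\frac{d}{d+2}\,cH-\frac2{d+2}M
\end{equation}
is pseudo-effective. Since \(M\) is pseudo-effective and \(B\le D_w\), the number \(cd/(d+2)\) has the property required of \(c\). Starting with a large \(c\) and iterating, we may let \(c\) tend to zero in \eqref{eqn: iteration}.
\end{proof}

Now let \(f:(X,\Delta)\to Y\) be as in the introduction, and take its model. Let \(\mu:Y_1\to Y\) be a log resolution of \(D\) which is an isomorphism outside \(\Sing D\). Blowing up \(X'\) over \(\Sing D\), we obtain a model \((X'_1,E_1,f_1',D_1,A_1)\) over \(Y_1\). Here \(D_1\) and \(E_1\) are the preimages of \(D\) and \(E\), and \(K_{X_1'}+E_1-A_1\) is the pullback of \(K_X+\Delta\).

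By Theorem \ref{thm: poles}, the numbers \(\alpha_P\) are admissible at the strict transforms of the components of \(D\). At the exceptional divisors we use \(\alpha=0\). The resulting boundary \(B_1\) has simple normal crossing support and satisfies \(\mu_*B_1\le B_f\).

\subsection{Proof of Theorem \ref{thm: descent}}

For sufficiently divisible \(N\), the hypothesis gives an inclusion
\[
\O_{Y_1}(N\mu^*M)\subset f'_{1*}\O\big(N(K_{X_1'}+E_1-A_1)\big).
\]
By Proposition \ref{prop: main}, the divisor \(K_{Y_1}+B_1-\frac2{d+2}\mu^*M\) is pseudo-effective. So is its pushforward to \(Y\), which proves the first assertion. For the last assertion, take \(M=0\), or take \(M\) small and ample. \qed

\subsection{Proof of Theorem \ref{thm: superadditivity}}

We may assume \(\kappa:=\kappa(X,K_X+\Delta)\ge0\). Choose a sufficiently divisible \(N_0\) such that \(\mathsf V=H^0(X,N_0(K_X+\Delta))\) defines a rational map with image of dimension \(\kappa\). For general \(y\in Y_1\), let \(W_y\) be the closure of the image of the fiber over \(y\). Then \(\dim W_y\le\kappa(F,K_F+\Delta|_F)\).

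Choose \(k\) such that the general \(W_y\) is cut out by forms of degree \(k\). Put \(N=kN_0\), and let \(\cE\) be the image of
\[
\Sym^k\mathsf V\otimes\O_{Y_1}\to f'_{1*}\O\big(N(K_{X_1'}+E_1-A_1)\big).
\]
For general \(y\), the kernel of \(\Sym^k\mathsf V\to\cE\otimes\C(y)\) consists of the forms vanishing on \(W_y\). So \(W_y\) is determined by the image of \(y\) under the rational map to a Grassmannian defined by \(\cE\). The Pl\"ucker coordinates of this map are sections of \(\det\cE\). Hence the \(W_y\) form a family of dimension at most \(\kappa(Y_1,\det\cE)\). Their union is dense in the image of \(X\), so
\[
\kappa\le\kappa(F,K_F+\Delta|_F)+\kappa(Y_1,\det\cE).
\]
The line bundle \(\det\cE\) is effective. By Proposition \ref{prop: main}, the divisor \(K_{Y_1}+B_1-\epsilon c_1(\cE)\) is pseudo-effective for some \(\epsilon>0\). By \cite[V.2.7]{Nak04}, we conclude that
\[
\kappa(Y_1,\det\cE)\le\kappa_\sigma(Y_1,K_{Y_1}+B_1)\le\kappa_\sigma(Y,K_Y+B_f).
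\]
This proves the theorem. We also have \(\kappa(Y_1,K_{Y_1}+B_1)\le\kappa(Y,K_Y+B_f)\), which was used in Remark \ref{rmk: abundance}. \qed

\subsection{Proofs of the corollaries}

In Corollary \ref{cor: topological}, we have \(B_f\le D\), so Theorem \ref{thm: superadditivity} applies. In Corollary \ref{cor: degree}, rules (b) and (c) both give \(\alpha_P=\widetilde\alpha_P\), so
\[
B_f\le\sum_P\Big(1-\frac{2\widetilde\alpha_P}{d+2}\Big)P.
\]
Theorem \ref{thm: descent} gives \(\deg B_f\ge n+1\), with strict inequality if \(K_X\) is big. For nodal fibers, \(\widetilde\alpha_P=(d+1)/2\). \qed

\section{Boundary examples and further remarks}
\label{sec: examples}

We first construct the families of Theorem \ref{thm: optimal}. They compactify covers of the Laurent polynomials which Givental and Hori-Vafa associate with complete intersections of quadrics. No result from mirror symmetry is used.

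\begin{proof}[Proof of Theorem \ref{thm: optimal}]
Put \(\ell=2\alpha\) and \(k=d+2-\ell\ge1\). Let \(g(u)=\prod_{i=1}^k(u_i+u_i^{-1})\), a rational function on \(W=(\P^1)^k\). Consider the smooth variety
\[
V=\{z_1^2+\dots+z_\ell^2=tz_0^2\}\subset\P^\ell\times\A^1,
\]
with the rational function \(\chi=z_1\cdots z_\ell/z_0^\ell\). Let \(o\in V\) be the point \(z_1=\dots=z_\ell=t=0\). The zeros and poles of \(\chi/g\) form a simple normal crossing divisor \(H\) on \(V\times W\). Away from \(o\times W\), all of its strata are smooth over \(\A^1\). Let \(U_0\) be the smooth irreducible \((d+1)\)-fold \(\{\chi=g\}\) in the complement of \(H\).

\textit{Critical points on \(U_0\).} Set \(z_0=1\). By Lagrange multipliers, the critical points of \(t\) are given by \(dg=0\) and \(z_1^2=\dots=z_\ell^2=\zeta\). Thus \(u_i=\pm1\) and \(\zeta^\ell=4^k\), and there are exactly \(\ell\) critical values \(t=\ell\zeta\), all nonzero. Eliminating \(z_\ell\) gives
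\begin{equation}
\label{eqn: Laurent}
t=z_1^2+\dots+z_{\ell-1}^2+\frac{g(u)^2}{z_1^2\cdots z_{\ell-1}^2}.
\end{equation}
In logarithmic coordinates, the Hessian at a critical point has the two diagonal blocks \(4\zeta(\delta_{ij}+1)\) and \(2\zeta(\delta_{ij})\). So the critical points are nodes.

\textit{Compactification.} For each pair consisting of a zero component of \(\chi/g\) and a pole component not contained in \(z_0=0\), in some order, blow up the intersection of their strict transforms. Let \(U\) be the functorial resolution of the closure of \(U_0\). It is projective over \(\A^1\).

Near a point of \(H\) outside \(o\times W\), there are \'etale coordinates in which \(H\) is a union of coordinate hyperplanes, \(\chi/g\) is a Laurent monomial in the corresponding coordinates, and \(t\) is one of the other coordinates. The whole construction is locally a product with the \(t\)-line there. So \(U\to\A^1\) is smooth over such points.

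The closure of \(U_0\) meets \(o\times W\), and does so only over zeros or poles of \(g\). Near such a point, we can make \(\chi/g\) a Laurent monomial with exponents \(\pm1\) by rescaling a coordinate of \(W\). The blow-ups are toric and turn it into a morphism to \(\P^1\). Its level set \(\chi/g=1\) is therefore smooth and transverse to the boundary. Each exceptional divisor occurs in the divisor of at most one \(z_j\), with multiplicity one. So at every point of \(U\) over \(o\times W\), suitable coordinates give
\[
t=m_1^2+\dots+m_\ell^2,
\]
where the \(m_j\) are nonconstant squarefree monomials in disjoint sets of variables. Each \(m_j^2\) has minimal exponent \(1/2\). Minimal exponents add under sums in disjoint variables \cite{Sai94}, so the fiber over \(0\) has minimal exponent \(\ell/2=\alpha\).

Extend \(U\to\A^1\) to \(f:X\to\P^1\), with \(X\) smooth and projective and \(E=f^{-1}(\infty)\) a simple normal crossing divisor. Then \(\alpha_\infty=0\), and
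\begin{equation}
\label{eqn: degree two}
\deg B_f\le1+\Big(1-\frac{\ell}{d+2}\Big)+\ell\cdot\frac1{d+2}=2.
\end{equation}

\textit{Effectivity.} The variety \(X\) is birational to the torus with coordinates \(z_1,\dots,z_{\ell-1}\), \(u_1,\dots,u_k\). The invariant volume form has at most simple poles on \(X\), and only along divisors which define monomial valuations. The origin lies in the interior of the Newton polytope of \eqref{eqn: Laurent}, so \(t\) has a pole along every such divisor. Hence \(K_X+E\) is effective. By Theorem \ref{thm: descent}, equality holds in \eqref{eqn: degree two}. In particular, rule (a) does not apply at \(0\), and \(\alpha_0=\alpha\).
\end{proof}

The next two examples concern the hypotheses of Corollary \ref{cor: topological}.

\begin{ex}[Log canonicity is needed]
\label{ex: not lc}
Let \(X\to\P^1\) be the Hirzebruch surface with fiber \(F\) and disjoint sections \(S_\pm\) of self-intersection \(\pm a\). Put \(\Delta=S_-+(1+\epsilon)S_+\), with \(\epsilon>0\) rational. The pair is Zariski locally trivial over \(\P^1\). However,
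\[
K_X+\Delta\sim_\Q\epsilon S_-+(\epsilon a-2)F
\]
is big as soon as \(\epsilon a>2\).
\end{ex}

\begin{ex}[Properness is needed]
\label{ex: not proper}
We use affine modifications of the kind studied by Kaliman \cite{Kal94}. Let \(S\) be the product of two copies of Ramanujam's contractible surface \cite{Ram71}. It is of log general type and is diffeomorphic to \(\mathbb R^8\). Blow up one point in each of three fibers of \(S\times\P^1\to\P^1\), and remove the strict transforms of these fibers. We obtain a smooth morphism \(U\to\P^1\) whose fibers are \(S\) or \(\A^4\). A surjective submersion with all fibers diffeomorphic to a Euclidean space is a fiber bundle \cite{Mei02}.

On the natural compactification of \(U\), the log canonical divisor is the pullback of that of \(S\times(\P^1\setminus\{3\text{ points}\})\), plus three times the exceptional divisors. So \(U\) is of log general type, although it is a fiber bundle over \(\P^1\). Thus it is not enough to trivialize the complement of the boundary.
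\end{ex}

\begin{rmk}
Two questions remain open. First, we do not determine the best coefficient when \(2\alpha_P\) is not an integer. The proof of case (b) gives the pole bound \(\lfloor d+2-2\alpha_P\rfloor\), so a small improvement is possible there. Second, let \(X\to Y\) be a projective topological fiber bundle whose total space is not log canonical. Superadditivity can still be formulated with the Kodaira dimensions of resolutions, and we do not know whether it holds. Our argument needs a divisor that is \(\Q\)-Cartier on \(X\) and whose log discrepancy divisor \(A\) is effective.
\end{rmk}

\begin{thebibliography}{JKSY22}

\bibitem[Ara26a]{Ara26a} \emph{Arakelov inequalities over higher-dimensional bases and the Kodaira-Spencer map}, arXiv:2612.23865 (2026).

\bibitem[Ara26b]{Ara26b} \emph{Sharp Arakelov type inequalities and ball uniformization}, arXiv:2612.26052 (2026).

\bibitem[CP19]{CP19} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

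\bibitem[CM25]{CM25} Q. Chen and M. Musta\c{t}\u{a}, \emph{A birational description of the minimal exponent}, arXiv:2502.07233 (2025).

\bibitem[FF24]{FF24} O. Fujino and T. Fujisawa, \emph{On the Kodaira dimension}, arXiv:2407.09210 (2024).

\bibitem[GKP16]{GKP16} D. Greb, S. Kebekus, and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[Has18]{Has18} K. Hashizume, \emph{On the non-vanishing conjecture and existence of log minimal models}, Publ. RIMS \textbf{54} (2018).

\bibitem[JKSY22]{JKSY22} S.-J. Jung, I.-K. Kim, M. Saito, and Y. Yoon, \emph{Brian\c{c}on-Skoda exponents and the maximal root of reduced Bernstein-Sato polynomials}, Selecta Math. \textbf{28} (2022).

\bibitem[Kal94]{Kal94} S. Kaliman, \emph{Exotic analytic structures and Eisenman intrinsic measures}, Israel J. Math. \textbf{88} (1994).

\bibitem[KK10]{KK10} J. Koll\'ar and S. Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. \textbf{23} (2010).

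\bibitem[Kov96]{Kov96} S. Kov\'acs, \emph{Smooth families over rational and elliptic curves}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem[Kov00]{Kov00} S. Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000).

\bibitem[KT24]{KT24} S. Kov\'acs and B. Taji, \emph{Arakelov inequalities in higher dimensions}, J. Reine Angew. Math. \textbf{806} (2024).

\bibitem[Lau83]{Lau83} G. Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des \(\mathcal D\)-modules filtr\'es}, Lecture Notes in Math. \textbf{1016}, Springer, 1983.

\bibitem[LTZ18]{LTZ18} X. Lu, S.-L. Tan, and K. Zuo, \emph{Singular fibers and Kodaira dimensions}, Math. Ann. \textbf{370} (2018).

\bibitem[Mei02]{Mei02} G. Meigniez, \emph{Submersions, fibrations and bundles}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem[MP19]{MP19} M. Musta\c{t}\u{a} and M. Popa, \emph{Hodge ideals for \(\Q\)-divisors: birational approach}, J. \'Ec. polytech. Math. \textbf{6} (2019).

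\bibitem[MP20]{MP20} M. Musta\c{t}\u{a} and M. Popa, \emph{Hodge ideals for \(\Q\)-divisors, \(V\)-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[Ope26a]{Ope26a} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Ope26b]{Ope26b} OpenAI, \emph{Orbifold and logarithmic Iitaka subadditivity}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Ope26c]{Ope26c} OpenAI, \emph{The reverse logarithmic Kodaira inequality and additivity}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Par22]{Par22} S. G. Park, \emph{Viehweg hyperbolicity for Whitney equisingular families with Gorenstein rational singularities}, preprint, 2022.

\bibitem[Par26]{Par26} S. G. Park, \emph{Logarithmic base change theorem and smooth descent of positivity of log canonical divisor}, Algebra Number Theory \textbf{20} (2026). Numbering as in arXiv:2210.02825.

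\bibitem[PP24]{PP24} S. G. Park and M. Popa, \emph{Hodge symmetry and Lefschetz theorems for singular varieties}, preprint, 2024.

\bibitem[Pop21]{Pop21} M. Popa, \emph{Conjectures on the Kodaira dimension}, preprint, 2021.

\bibitem[PS14]{PS14} M. Popa and C. Schnell, \emph{Kodaira dimension and zeros of holomorphic one-forms}, Ann. of Math. \textbf{179} (2014).

\bibitem[PS22]{PS22} M. Popa and C. Schnell, \emph{On the behavior of Kodaira dimension under smooth morphisms}, preprint, 2022.

\bibitem[Ram71]{Ram71} C. P. Ramanujam, \emph{A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. \textbf{94} (1971).

\bibitem[Sai88]{Sai88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988).

\bibitem[Sai90]{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990).

\bibitem[Sai94]{Sai94} M. Saito, \emph{On microlocal \(b\)-function}, Bull. Soc. Math. France \textbf{122} (1994).

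\bibitem[Sai00]{Sai00} M. Saito, \emph{Mixed Hodge complexes on algebraic varieties}, Math. Ann. \textbf{316} (2000).

\bibitem[She26]{She26} J. Shentu, \emph{Arakelov inequality for families of pairs}, arXiv:2605.24323 (2026).

\bibitem[VZ01]{VZ01} E. Viehweg and K. Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem[VZ06]{VZ06} E. Viehweg and K. Zuo, \emph{Numerical bounds for semi-stable families of curves or of certain higher-dimensional manifolds}, J. Algebraic Geom. \textbf{15} (2006).

\end{thebibliography}

\end{document}
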